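\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{citedtheorem}{Theorem}
\renewcommand{\thecitedtheorem}{\Alph{citedtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}

\title[Euclidean embeddings and Bakry--\'Emery curvature]{Euclidean embeddings of graphs\\ with nonnegative Bakry--\'Emery curvature}
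\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider connected graphs of maximum degree at most $d$ whose normalized or non-normalized Laplacian satisfies $\CD(0,\infty)$. We prove that every such graph admits a map $F:V\to\R^N$ with
\[
 \dist(x,y)\le|F(x)-F(y)|\le C\dist(x,y)\qquad(x,y\in V),
\]
where $N$ and $C$ depend only on $d$. This is strictly stronger than volume doubling. The main tool is a rigidity theorem that fails on manifolds: an almost linear function on a ball of any radius has no degenerate points, and rounding its increments gives an operator that commutes exactly with the Laplacian. We give applications to finitely generated groups and to harmonic functions of linear growth.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and previous results}
The theory of manifolds with nonnegative Ricci curvature has two layers. The first consists of estimates, such as volume doubling and the Poincar\'e and Harnack inequalities. The second, which begins with the splitting theorems of Cheeger--Gromoll \cite{CG} and Cheeger--Colding \cite{CC}, asks how Euclidean the metric itself must be. This paper concerns the second layer for graphs.

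The Bakry--\'Emery condition $\CD(0,\infty)$ \cite{BE,LinYau} is a standard discrete substitute for nonnegative Ricci curvature. Cushing, Liu, and Peyerimhoff \cite{CLP} conjectured that it forces polynomial growth when degrees are bounded. After partial results in \cite{Munch,RP,BPS}, the conjecture was settled by Guo, Huang, and Huang \cite{GHH}. Ding, Liu, and Zhou \cite{DLZ} then treated weighted graphs, proved log-Harnack and Li--Yau inequalities, and found the sharp growth exponent.

\begin{citedtheorem}[\cite{GHH,DLZ}]\label{thm:A}
A connected graph of maximum degree at most $d$ satisfying $\CD(0,\infty)$ is volume doubling and supports a scale-invariant Poincar\'e inequality. Moreover, $|B(o,R)|\le CR^{\lfloor d/2\rfloor}$ for $R\ge1$. All constants depend only on $d$.
\end{citedtheorem}

Doubling is necessary for a bi-Lipschitz embedding into some $\R^N$. By Assouad's theorem \cite{Assouad}, it is sufficient if $\dist$ is replaced by $\dist^\theta$ with $\theta<1$. For the metric itself it is not sufficient. The discrete Heisenberg group satisfies doubling and the Poincar\'e and Harnack inequalities, yet it embeds in no Euclidean space \cite{Pansu,Semmes}. Thus Theorem~\ref{thm:A} leaves open whether nonnegatively curved graphs have Euclidean geometry or can contain nilpotent geometry.

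The closest embedding theorems concern flat spaces. Khot and Naor \cite{KN} and Haviv and Regev \cite{HR} embedded flat tori, the continuous analogues of finite abelian Cayley graphs. Eriksson-Bique \cite{EB} embedded all complete flat orbifolds with constants depending only on the dimension. These results rely on an explicit quotient structure. A graph satisfying $\CD(0,\infty)$ comes with no such structure. It may collapse at many unrelated scales, and it may have cone points, as the finely subdivided surface of a cube does. We know of no uniform embedding theorem for manifolds with nonnegative Ricci curvature.

\subsection{Main results}
Fix a finite set $Q\subset(0,1]$ and $\kappa\ge1$. Let $P=(p(x,y))$ be an irreducible Markov kernel on an at most countable set $V$, with reversible measure $m$ and generator $L=P-I$. Write $x\sim y$ if $x\ne y$ and $p(x,y)>0$, and let $\dist$ be the graph distance. We call the chain \emph{admissible} if it satisfies $\CD(0,\infty)$ and
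\begin{equation}\label{eq:geometry}
 p(x,y)\in Q\quad(x\sim y),\qquad m(x)\le\kappa\,m(y)\quad(x,y\in V).
\end{equation}
Condition \eqref{eq:geometry} covers simple graphs of maximum degree at most $d$. For the non-normalized Laplacian $\Delta$, take $P=I+\Delta/d$, $Q=\{1/d\}$, and $\kappa=1$. For the normalized Laplacian, take $Q=\{1,1/2,\dots,1/d\}$ and $\kappa=d$.

\begin{theorem}[Euclidean embedding]\label{thm:main}
There are $N$ and $C$, depending only on $Q,\kappa$, such that every admissible chain has a map $F:V\to\R^N$ with
\[
 \dist(x,y)\le|F(x)-F(y)|\le C\dist(x,y)\qquad(x,y\in V).
\]
\end{theorem}

The theorem applies to finite and infinite graphs alike. The constants must depend on the degree, since the $d$-dimensional hypercube requires distortion $\sqrt d$ \cite{Enflo}.

The proof rests on the following rigidity theorem. We write $\nabla_{xy}u=u(y)-u(x)$ and $|\nabla u|=\sqrt{\Gamma u}$, with $\Gamma$ as in Section~\ref{sec:prelim}.

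\begin{theorem}[Rigidity of almost linear functions]\label{thm:rigidity}
There is $K=K(Q,\kappa)$ such that for every $\eta>0$ there is $\delta=\delta(\eta,Q,\kappa)>0$ with the following property. Let $R\ge1$, and let $u$ be a function on an admissible chain with
\begin{equation}\label{eq:almost}
 \Gamma u(o)\ge1-\delta,\qquad
 \Gamma u\le1\ \text{ and }\ R|Lu|+R^2|\nabla Lu|\le\delta\quad\text{on }B(o,KR).
\end{equation}
Then $\Gamma u\ge1-\eta$ at every vertex of $B(o,R)$. Moreover, there is an operator
\begin{equation}\label{eq:D}
 Dg(x)=\frac12\sum_yp(x,y)\,\omega(x,y)\nabla_{xy}g
\end{equation}
such that $|\omega(x,y)-\nabla_{xy}u|\le\eta$ and $LDg(x)=DLg(x)$ for all $x\in B(o,R)$, all $y\sim x$, and all functions $g$.
\end{theorem}

The point is that $\delta$ does not depend on $R$. On manifolds even the first conclusion is false. On a plane cone of angle slightly less than $2\pi$, smoothed at a tiny scale, an almost linear harmonic function has almost vanishing gradient at the tip.

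\begin{corollary}\label{cor:groups}
A finitely generated group embeds quasi-isometrically into some admissible chain if and only if it is virtually abelian.
\end{corollary}

Related restrictions on groups and transitive graphs under nonnegative Ollivier curvature appear in \cite{BB,BHM}.

\begin{corollary}\label{cor:harmonic}
On an admissible chain, every harmonic function $u$ of at most linear growth has constant $\Gamma u$. These functions form a space of dimension at most $1+\lfloor\min_x\deg(x)/2\rfloor$.
\end{corollary}

The dimension bound is attained on $\Z^n$. It is the analogue of a theorem of Li and Tam \cite{LiTam}.

\subsection{Proof strategy}
We start from a discovery of \cite{DLZ}: if $\Gamma_2f$ vanishes identically, then the kernels $p(x,y)e^{i\theta\nabla_{xy}f}$ commute. For an almost linear $u$, we round the increments to a fixed finite set. The resulting operator $D$ commutes with $L$ off a bad set. The commutator is essentially symmetric, so the bad set enters the equation for $Du$ only through a divergence term. A Sobolev inequality shows that this term is of higher order. An induction over scales then shows that the bad set is empty.

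Theorem~\ref{thm:main} is proved by downward induction on the number $k$ of almost linear coordinates carried by a ball. Summing single-scale embeddings, as in \cite{Assouad}, loses a logarithm. We avoid the loss by using the commuting operators as translations, which makes each single-scale map nearly constant along the $k$ coordinates. The gradient of such a map must decay geometrically until a $(k+1)$-st coordinate appears. The sum over scales therefore converges.

Splitting maps and the organization by their number follow \cite{CC,CN}. The colouring and Whitney gluing in Section~\ref{sec:embedding} follow \cite{Assouad,LP,Seo,EB}.

\subsection*{Use of artificial intelligence}
This article was written by an artificial intelligence system and has not been refereed.

\section{Preliminaries}\label{sec:prelim}

\subsection{The heat semigroup and curvature}
All chains below are admissible. Put $\eps=\min Q$ and $d=\lfloor1/\eps\rfloor$, so that all degrees are at most $d$. Constants $c,C>0$ depend only on $Q,\kappa$ unless stated otherwise. Balls are closed. We write
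\[
 \vol(A)=\sum_{x\in A}m(x),\qquad \ip fg=\sum_xm(x)f(x)g(x),\qquad
 \avg_Af=\frac{\ip f{\1_A}}{\vol(A)}.
\]
The Bakry--\'Emery forms are
\[
 \Gamma(f,g)(x)=\frac12\sum_yp(x,y)\nabla_{xy}f\,\nabla_{xy}g,\qquad
 \Gamma_2f=\frac12L\Gamma f-\Gamma(f,Lf),
\]
where $\Gamma f=\Gamma(f,f)$. The condition $\CD(0,\infty)$ says that $\Gamma_2f\ge0$ for all $f$. Let $P_t=e^{tL}$, and let $h_t(x,y)=P_t\1_{\{y\}}(x)/m(y)$. For bounded $f$ one has \cite{LinLiu}
\begin{equation}\label{eq:gradient}
 \Gamma P_tf\le P_t\Gamma f,\qquad 2t\,\Gamma P_tf\le P_tf^2.
\end{equation}

\subsection{Volume and heat kernel estimates}

\begin{theorem}[{\cite[Theorems~1.1, 5.3, 5.5, 6.7 and Lemma~5.1]{DLZ}}]\label{thm:DLZ}
The following hold for every $o\in V$ and $R>0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $\vol(B(o,2R))\le C\vol(B(o,R))$.
\item With $B=B(o,R)$, every $f$ satisfies $\avg_B|f-\avg_Bf|^2\le CR^2\avg_B\Gamma f$.
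\item There is $0\le\chi_{o,R}\le1$, equal to one on $B(o,R)$ and to zero where $\dist(o,\cdot)\ge2R$, with $\Gamma\chi_{o,R}+|L\chi_{o,R}|\le CR^{-2}$.
\item If $R\ge1$ and $w\ge0$ solves $\partial_tw=Lw$ on $[0,5R^2]\times B(o,2R)$, then
\[
 \sup_{[R^2,2R^2]\times B(o,R)}w\le C\inf_{[4R^2,5R^2]\times B(o,R)}w.
\]
\item For bounded $f\ge0$ and $0<s<t$,
\[
 P_sf(x)\le(t/s)^Ce^{C\dist(x,y)^2/(t-s)}P_tf(y).
\]
\end{enumerate}
\end{theorem}

We use the standard consequences of (i) and (ii). First, $\vol(B(x,r))\le Cm(x)r^{n_0}$ for $r\ge1$ and some exponent $n_0$. Second, by \cite[Theorem~5.1]{HK} there is $q>2$ such that, for $B=B(x,r)$,
\begin{equation}\label{eq:sobolev}
 \bigl(\avg_B|f-\avg_Bf|^q\bigr)^{2/q}\le Cr^2\avg_{B(x,5r)}\Gamma f.
\end{equation}
Third, the heat kernel estimates of \cite{Delmotte} give, for $t\ge1$,
\begin{align}
 h_t(x,y)+\sqrt t\,|\nabla h_t(x,\cdot)|(y)
 &\le\frac{Ce^{-c\dist(x,y)/\sqrt t}}{\vol(B(x,\sqrt t))},\label{eq:upper}\\
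 h_t(x,y)&\ge\frac{c(A)}{\vol(B(x,\sqrt t))}\qquad\text{if }\dist(x,y)\le A\sqrt t.\label{eq:lower}
\end{align}
The gradient part of \eqref{eq:upper} follows from the bound on $h_t$. This is immediate for $t\le2$. For $t\ge2$, \eqref{eq:gradient} gives $t\Gamma h_t(x,\cdot)\le\|h_{t/2}(x,\cdot)\|_\infty h_t(x,\cdot)$. Summing \eqref{eq:upper}, and counting jumps when $t<1$, we get
\begin{equation}\label{eq:displacement}
 P_t[\dist(x,\cdot)^2](x)\le C(1+t)\qquad(t\ge0).
\end{equation}

\begin{lemma}\label{lem:green}
There is $K_0\ge3$ with the following property. Let $R\ge1$, $a\ge0$, and $f\ge0$. If $w\ge0$ on $B(o,K_0R+1)$ and $Lw\le a-f$ on $B(o,K_0R)$, then
\[
 R^2\avg_{B(o,R)}f\le C\bigl(w(o)+aR^2\bigr).
\]
\end{lemma}
\begin{proof}
Let $P_t^U$ and $h_t^U$ be the Dirichlet semigroup and kernel of $U=B(o,K_0R)$. Duhamel's formula gives
\[
 \int_0^{5R^2}P_t^Uf(o)\dd t\le w(o)+5aR^2.
\]
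Applied to $\chi_{o,K_0R/2}$, it gives $P^U_{R^2/2}\1(o)\ge1-CK_0^{-2}\ge1/2$ for large $K_0$. By Cauchy--Schwarz, $h^U_{R^2}(o,o)\ge1/(4\vol(U))$. Theorem~\ref{thm:DLZ}(iv) now yields $h_t^U(o,y)\ge c/\vol(U)$ for $4R^2\le t\le5R^2$ and $y\in B(o,R)$. Doubling finishes the proof.
\end{proof}

\begin{lemma}[Single-scale maps]\label{lem:single}
For $A\ge1$ and $r>0$ there is $H:V\to[0,r]^{N(A)}$ with $1$-Lipschitz coordinates such that $|H(x)-H(y)|\ge r/(4A)$ whenever $r/A\le\dist(x,y)\le Ar$.
\end{lemma}
\begin{proof}
Put $a=r/(4A)$ and take a maximal $a$-separated set. By doubling, it splits into $N(A)$ classes $X_i$, each $2Ar$-separated. Set $H_i=\min\{\dist(\cdot,X_i),2a\}$. Choose $i$ with $\dist(x,X_i)\le a$. Then $H_i(x)\le a$ and $H_i(y)=2a$.
\end{proof}

\subsection{Flat functions}
Call $f$ \emph{flat} if $\Gamma_2f\equiv0$. Flat functions form a vector space, since $\Gamma_2$ is positive semidefinite. For any function $u$, let
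\[
 \nu_u(x)=\sum_yp(x,y)\,\delta_{\nabla_{xy}u}
\]
be the law of its increment at $x$.

\begin{theorem}[{\cite[Proposition~7.1 and Lemmas~7.3--7.5]{DLZ}}]\label{thm:flat}
A function $f$ is flat if and only if $Lf=0$ and $\Gamma f$ is constant. In that case $\nu_f(x)$ does not depend on $x$, and the kernels $p(x,y)e^{i\theta\nabla_{xy}f}$, $\theta\in\R$, commute. The space of flat functions modulo constants has dimension at most $\lfloor\deg(x)/2\rfloor$ for every $x$.
\end{theorem}

\begin{lemma}\label{lem:commute}
Let $f_1,f_2$ be flat and let $\psi_1,\psi_2:\R\to\R$ be arbitrary. Then the kernels $p(x,y)\psi_j(\nabla_{xy}f_j)$ commute with each other and with $P$. If $\psi_1$ is odd, the rows of the first kernel sum to zero.
\end{lemma}
\begin{proof}
The pair $(\nabla_{xy}f_1,\nabla_{xy}f_2)$ takes finitely many values on the support of $P$. For a suitable $\lambda$ it is therefore determined by $\nabla_{xy}f$, where $f=f_1+\lambda f_2$. Every function on a finite subset of $\R$ is a finite combination of exponentials $e^{i\theta s}$. Thus Theorem~\ref{thm:flat}, applied to $f$, gives the commutation.

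Let $k_s$ be the mass of $\nu_{f_1}$ at $s$. Reversibility gives $k_s\vol(B(o,n))\le k_{-s}\vol(B(o,n+1))$ for all $n$. Polynomial growth forces $k_s\le k_{-s}$, so $\nu_{f_1}$ is symmetric.
\end{proof}

\section{Rigidity of almost linear functions}

\subsection{Local models}
The compactness argument in the next lemma resembles \cite[Lemma~7.8]{DLZ}. Because $Q$ is finite, the model can be taken to agree exactly with the given chain.

\begin{lemma}\label{lem:model}
There are a power of two $\rho\ge2$ and a constant $C_1$ with the following property. For every $x\in V$ there is an admissible chain $H_x$ containing a ball of radius two that is identified with $B(x,2)$, preserving the centre and the transition probabilities. For every $u:V\to\R$ there is a flat function $u^x$ on $H_x$ with
\begin{equation}\label{eq:model}
 |\nabla_{yz}u-\nabla_{yz}u^x|\le\gamma_u(x):=\Bigl(C_1\sum_{w\in B(x,\rho)}\Gamma_2u(w)\Bigr)^{1/2}
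 \qquad(y,z\in B(x,2)).
\end{equation}
\end{lemma}
\begin{proof}
For each radius there are finitely many isomorphism types of rooted balls with their transition probabilities. The ratios $m(y)/m(z)$ are determined by these probabilities along paths, so admissibility passes to local limits. Hence rooted admissible chains form a compact space under local convergence.

Fix a rooted chain $(H,o)$. Let $N_r$ be the kernel of the nonnegative quadratic form $\sum_{B(o,r)}\Gamma_2$ on functions on $B(o,r+2)$. For fixed $s$, the restrictions of $N_r$ to $B(o,s)$ decrease with $r$, so they stabilize at a space $M_s$. Each restriction map $M_{s+1}\to M_s$ is onto. Therefore every element of $M_2$ extends to a flat function on $H$.

Choose $r=r(H,o)$ so that $N_r$ restricts to $M_2$. The form $\sum_{B(o,r)}\Gamma_2$ dominates a positive multiple of the squared distance to $N_r$. This gives \eqref{eq:model}, with model $H$, for every rooted chain whose ball of radius $r+2$ is isomorphic to that of $(H,o)$. These chains form a neighbourhood of $(H,o)$. A finite subcover gives uniform $\rho$ and $C_1$.
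\end{proof}

Let $\sigma_u(x):(0,1)\to\R$ be the quantile function of $\nu_u(x)$. Its jumps lie in a finite set determined by $Q$. Thus $\sigma_u$ takes values in a fixed finite-dimensional space $\mathcal S$ of step functions. We write $|\cdot|$ for the supremum norm on $\mathcal S$ and $\|\cdot\|_2$ for the equivalent $L^2(0,1)$ norm. Since $\sigma_{u^x}$ is constant on $H_x$, \eqref{eq:model} gives
\begin{equation}\label{eq:kato}
 |\sigma_u(y)-\sigma_{u^x}|\le\gamma_u(x),\qquad
 |\sigma_u(y)-\sigma_u(x)|\le2\gamma_u(x)\qquad(y\in B(x,1)).
\end{equation}

\begin{lemma}\label{lem:identity}
Let $\psi$ be odd. Put
\[
 J(x,y)=\tfrac12p(x,y)\psi(\nabla_{xy}u),\qquad Dg=Jg-g\,J\1,\qquad S=PJ-JP.
\]
For every finitely supported $\phi$,
\[
 \ip{Du}{L\phi}=\ip{DLu}{\phi}+2\ip{J\1}{\Gamma(u,\phi)+\phi Lu}
 -\frac12\sum_{x,y}m(x)S(x,y)\nabla_{xy}u\,\nabla_{xy}\phi.
\]
\end{lemma}
\begin{proof}
We have $\ip{Du}{L\phi}=\ip{Su+JLu}{\phi}-\ip{J\1}{uL\phi}$. The kernel $J$ is antisymmetric with respect to $m$, so $S$ is symmetric. Hence
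\[
 \ip{Su}\phi=\ip{S\1}{u\phi}-\frac12\sum_{x,y}m(x)S(x,y)\nabla_{xy}u\,\nabla_{xy}\phi.
\]
Since $S\1=LJ\1$, the first term equals $\ip{J\1}{uL\phi+\phi Lu+2\Gamma(u,\phi)}$. Finally, $JLu=DLu+Lu\,J\1$.
\end{proof}

\subsection{The rigidity theorem}
We prove a more precise form of Theorem~\ref{thm:rigidity}. Fix $K=2000\rho K_0$.

\begin{proposition}\label{prop:rigidity}
For every $\eta>0$ there is $\delta>0$ such that, if $R\ge1$ and \eqref{eq:almost} holds, there is an odd function $\psi$ with $|\psi|\le\sqrt{2/\eps}$ and the following property. For every $x\in B(o,R)$ we have $\Gamma u(x)\ge1-\eta$, and for all $y\in B(x,1)$ and $z\sim y$,
\begin{equation}\label{eq:round}
 \psi(\nabla_{yz}u)=\psi(\nabla_{yz}u^x),\qquad|\psi(\nabla_{yz}u)-\nabla_{yz}u|\le\eta.
\end{equation}
\end{proposition}
\begin{proof}
Otherwise, for some $\eta$ there is a sequence of counterexamples with $\delta\to0$. We suppress the index. After rounding $R$ up and replacing $\delta$ by $4\delta$, we may assume that $R$ is a power of two and that the hypotheses hold on $B(o,KR/2)$. Write $\sigma=\sigma_u$ and $\gamma=\gamma_u$.

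\emph{The top scale.}
The function $w=1-\Gamma u$ is nonnegative on $B(o,KR/2)$, and there $Lw\le2\delta R^{-2}-2\Gamma_2u$. Lemma~\ref{lem:green} at radius $600\rho R$ gives
\[
 R^2\avg_{B(o,500\rho R)}\gamma^2\le C\delta.
\]
The means of $\sigma$ over $B(o,100\rho R)$ are bounded. Along a subsequence they converge to some $\sigma^*\in\mathcal S$. By \eqref{eq:kato} and the Poincar\'e inequality,
\begin{equation}\label{eq:top}
 \avg_{B(o,100\rho R)}\bigl(|\sigma-\sigma^*|^2+R^2\gamma^2\bigr)\longrightarrow0.
\end{equation}

\emph{Rounding.}
Let $\Lambda$ consist of $0$ and the values of $\pm\sigma^*$. Choose $0<\tau\le\eta/2$ such that $\Lambda$ is $8\tau$-separated. Choose $\psi$ odd, $2$-Lipschitz, bounded by $\sqrt{2/\eps}$, and equal to $\lambda$ on $[\lambda-2\tau,\lambda+2\tau]$ for each $\lambda\in\Lambda$. In the rest of this proof, constants may depend on $\tau$, which is fixed along the sequence. Define $J,D,S$ as in Lemma~\ref{lem:identity}, and let
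\[
 \mathcal B=\{|\sigma-\sigma^*|>\tau\}\cup\{\gamma>\tau/2\}.
\]

Suppose $x\notin\mathcal B$. By \eqref{eq:kato}, each increment of $u^x$ is within $3\tau/2$ of a point of $\Lambda$. The corresponding increment of $u$ is within $2\tau$ of that point. Thus \eqref{eq:round} holds at $x$. For arbitrary $x$, compare $J$ with the kernel $\frac12p(y,z)\psi(\nabla_{yz}u^x)$ on $H_x$. Lemma~\ref{lem:commute} and \eqref{eq:model} give
\begin{equation}\label{eq:defect}
 |J\1(x)|+\sum_y|S(x,y)|\le C\gamma(x)\1_{\mathcal B}(x).
\end{equation}
Set $Z=\Gamma u-2Du+\frac12\|\sigma^*\|_2^2$. Off $\mathcal B$ we have $\psi\circ\sigma=\sigma^*$, so $Z=\frac12\|\sigma-\sigma^*\|_2^2$ there. Hence, on $B(o,KR/2)$,
\begin{equation}\label{eq:Z}
 Z\ge c|\sigma-\sigma^*|^2-C\1_{\mathcal B},\qquad
 |Z|\le C|\sigma-\sigma^*|^2+C\1_{\mathcal B}.
\end{equation}

\emph{An inequality across scales.}
Fix $x\in B(o,R)$ and put $R'=16\rho R$. Below, $r$ and $s$ range over powers of two in $[1,R']$. Write $B_s=B(x,s)$, $V_s=\vol(B_s)$, and
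\[
 a(s)=\avg_{B_s}|\sigma-\sigma^*|^2,\qquad
 e(s)=s^2\avg_{B_{5s}}\gamma^2,\qquad
 b(s)=\avg_{B_s}\1_{\mathcal B}.
\]
For $r\le R$ set
\[
 G=\int_{r^2}^{4R^2}h_t(x,\cdot)\dd t,\qquad\chi=\chi_{x,6\rho R},\qquad\phi=\chi G.
\]
By \eqref{eq:upper},
\[
 |\nabla G|(y)+\frac{G(y)}R\le C\sum_{r\le s\le R}\frac s{V_s}e^{-c\dist(x,y)/s}.
\]
By doubling, the terms with $s<\dist(x,y)$ sum to at most $Cs'/V_{s'}$, where $s'$ is the first power of two not smaller than $\dist(x,y)$. We also have
\[
 L\phi=\chi\bigl(h_{4R^2}(x,\cdot)-h_{r^2}(x,\cdot)\bigr)+GL\chi+2\Gamma(\chi,G),
\]
and the last two terms vanish on $B_R$. Together with \eqref{eq:upper} and \eqref{eq:lower}, these facts give
\begin{gather}
 \phi\ge c\sum_{r\le s\le R}\frac{s^2}{V_s}\1_{B_{6\rho s}},\qquad
 \osc_{B(y,2)}\phi+\frac{\phi(y)}R\le C\sum_{r\le s\le R'}\frac s{V_s}\1_{B_s}(y),\label{eq:phi1}\\
 |L\phi+\chi h_{r^2}(x,\cdot)|\le\frac{C\1_{B_{R'}}}{V_{R'}},\qquad
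 \frac{c\1_{B_r}}{V_r}\le\chi h_{r^2}(x,\cdot)\le C\sum_{r\le s\le R'}\frac{\1_{B_s}}{V_s}.\label{eq:phi2}
\end{gather}

We estimate $\ip Z{L\phi}$ in two ways. By \eqref{eq:Z} and \eqref{eq:phi2},
\[
 \ip Z{L\phi}\le-c\,a(r)+Ca(R')+C\sum_{r\le s\le R'}b(s).
\]
On the other hand,
\[
 \ip Z{L\phi}=2\ip{\Gamma_2u}\phi+2\ip{\Gamma(u,Lu)}\phi-2\ip{Du}{L\phi}.
\]
By \eqref{eq:phi1}, the first term is at least $c\sum_{r\le s\le R}e(s)$. Expand the last term by Lemma~\ref{lem:identity}. Since $\ip\phi\1\le4R^2$, the terms containing $\Gamma(u,Lu)$ and $DLu$ are $O(\delta)$. By \eqref{eq:defect} and \eqref{eq:phi1}, the others are bounded in absolute value by
\[
 C\sum_{r\le s\le R'}s\avg_{B_s}(\gamma\1_{\mathcal B})\le C\sum_{r\le s\le R'}\sqrt{e(s)b(s)}.
\]
Therefore
\begin{equation}\label{eq:scales}
 a(r)+\sum_{r\le s\le R}e(s)\le C\bigl(\delta+a(R')\bigr)
 +C\sum_{r\le s\le R'}\Bigl(b(s)+\sqrt{e(s)b(s)}\Bigr).
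\end{equation}

\emph{The bad set is of higher order.}
We claim that, for some $\beta>0$,
\begin{equation}\label{eq:bad}
 b(s)\le Ce(s)^{1+2\beta}\qquad\text{whenever }a(s)\le\tau^2/4\text{ and }e(s)\le1.
\end{equation}
Indeed, the mean of $\sigma$ over $B_s$ is then within $\tau/2$ of $\sigma^*$. By \eqref{eq:sobolev} and \eqref{eq:kato}, the set $\{|\sigma-\sigma^*|>\tau\}$ has density at most $Ce(s)^{q/2}$ in $B_s$. The set $\{\gamma>\tau/2\}$ has density at most $Ce(s)s^{-2}$. If this second set meets $B_s$, then $e(s)\ge cs^{-n_0}$, and so $s^{-2}\le Ce(s)^{2/n_0}$. This proves \eqref{eq:bad}.

\emph{Induction over scales.}
By \eqref{eq:top} there are numbers $\delta'\to0$, independent of $x$, with $\delta\le\delta'$ and $a(s)+e(s)\le\delta'$ for $R\le s\le R'$. Suppose that the conditions in \eqref{eq:bad} hold for all $s\ge r$. Then \eqref{eq:scales} gives, for some $C_*\ge1$,
\[
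 a(r)+\sum_{r\le s\le R'}e(s)\le C_*\delta'+C_*\sum_{r\le s\le R'}e(s)^{1+\beta}.
\]
Assume inductively that $a(s)+e(s)\le2C_*\delta'$ for all $s\ge2r$. Doubling gives $a(r)+e(r)\le CC_*\delta'$. For small $\delta'$ the conditions in \eqref{eq:bad} therefore hold, and $C_*e(s)^\beta\le1/2$, for all $s\ge r$. Absorbing the last sum yields $a(r)+e(r)\le2C_*\delta'$.

At $r=1$ we obtain $|\sigma(x)-\sigma^*|^2+\gamma(x)^2\le C\delta'$. Thus $\mathcal B$ eventually misses $B(o,R)$, which gives \eqref{eq:round}. Moreover, $\Gamma u=\frac12\|\sigma\|_2^2$ converges uniformly on $B(o,R)$ to a constant. Evaluation at $o$ shows that this constant is one. This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Take $\omega(x,y)=\psi(\nabla_{xy}u)$. For $x\in B(o,R)$, \eqref{eq:round} shows that $LDg(x)$ and $DLg(x)$ can be computed in $H_x$ from $u^x$. By Lemma~\ref{lem:commute}, the corresponding kernel on $H_x$ has zero row sums and commutes with $P$.
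\end{proof}

\subsection{Splitting maps}
For $R\ge1$, call $u=(u_1,\dots,u_k):V\to\R^k$ a \emph{$(k,\eta)$-splitting map} on $B(o,R)$ if
\[
 |\Gamma(u_i,u_j)-\delta_{ij}|\le\eta,\qquad R|Lu_i|+R^2|\nabla Lu_i|\le\eta
\]
at every vertex of $B(o,R)$. This property passes to balls of radius $1\le r\le R$ contained in $B(o,R)$. For $k=0$ the condition is empty.

\begin{corollary}\label{cor:killing}
For every $\eta>0$ there is $\delta>0$ with the following property. If $R\ge1$ and $u$ is a $(k,\delta)$-splitting map on $B(o,KR)$, there are operators $D_1,\dots,D_k$ of the form \eqref{eq:D}, with coefficients bounded by $\sqrt{2/\eps}$, such that for every $g$,
\[
 LD_ig=D_iLg,\qquad D_iD_jg=D_jD_ig,\qquad
 |D_ig-\Gamma(u_i,g)|\le\eta|\nabla g|\qquad\text{on }B(o,R).
\]
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:rigidity}, with $\eta/2$, to each $u_i/\sqrt{1+\delta}$. The model $H_x$ does not depend on $i$, so Lemma~\ref{lem:commute} gives both commutation relations as above. For small $\delta$ the coefficients of $D_i$ are within $\eta$ of the increments of $u_i$, which gives the last bound.
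\end{proof}

We now fix a hierarchy of parameters. Let $\eta_{d+1}=1/(10(d+1))$. For $k=d,\dots,0$, choose $\eta_k\le\eta_{k+1}/2$ so that Corollary~\ref{cor:killing} holds with $\eta=\eta_{k+1}/2$ and $\delta=\eta_k$. Define the \emph{splitting radius}
\[
 r_k(x)=\sup\bigl(\{1\}\cup\{r\ge1:B(x,r)\text{ carries a }(k,\eta_k)\text{-splitting map}\}\bigr).
\]
It satisfies $r_k(x)\le r_k(y)+\dist(x,y)$. There are no $(d+1,\eta_{d+1})$-splitting maps, because the matrix $(\Gamma(u_i,u_j)(x))$ has rank at most $d$.

\section{Transversal maps}

\subsection{Gradient decay}

\begin{lemma}\label{lem:decay}
There is $0<\alpha\le1/2$ with the following property. Let $0\le k\le d$, $s\ge1$, and $\zeta\ge0$, and let $u$ be a $(k,\eta_k)$-splitting map on $B(x,s)$. Suppose that on $B(x,s)$,
\[
 |\nabla g|\le1,\qquad s|Lg|+s^2|\nabla Lg|\le1,\qquad
 |\Gamma(u_i,g)|\le\tfrac12\eta_{k+1}|\nabla g|+\zeta\quad(1\le i\le k).
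\]
Then $|\nabla g|(x)\le C(r_{k+1}(x)/s)^\alpha+C\zeta$.
\end{lemma}
\begin{proof}
Let $\delta\le\eta_{k+1}$ be given by Theorem~\ref{thm:rigidity} for $\eta=\eta_{k+1}$. Put $K_1=2K+1$ and $M(r)=\max_{B(x,r)}|\nabla g|$. We claim that, for $r_{k+1}(x)<r\le s/K_1$,
\begin{equation}\label{eq:onestep}
 M(r)\le\max\Bigl\{\sqrt{1-\delta}\,M(K_1r),\ \frac2\delta\Bigl(\frac rs+\zeta\Bigr)\Bigr\}.
\end{equation}
If not, $\hat g=g/M(K_1r)$ satisfies \eqref{eq:almost} with $R=2r$ and some $o\in B(x,r)$. Hence $1-\eta_{k+1}\le\Gamma\hat g\le1$ on $B(x,r)$. On this ball we also have $|\Gamma(u_i,\hat g)|\le\eta_{k+1}/2+\delta/2$. Thus $(u,\hat g)$ is a $(k+1,\eta_{k+1})$-splitting map on $B(x,r)$, contradicting $r>r_{k+1}(x)$.

Let $\theta=\max\{\sqrt{1-\delta},K_1^{-1/2}\}$. Iterating \eqref{eq:onestep} gives $M(sK_1^{-j})\le2\delta^{-1}(\theta^j+\zeta)$ as long as $sK_1^{-j}>r_{k+1}(x)$. The lemma follows with $K_1^{-\alpha}=\theta$, taking the smallest $\alpha$ over $k$.
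\end{proof}

\subsection{Translations}\label{sec:translations}
In this subsection $1\le k\le d$, and $u$ is a $(k,\eta_k)$-splitting map on $B(o,KR)$ with $u(o)=0$. Let $D_i$ be the operators of Corollary~\ref{cor:killing}, and put $D_v=\sum_iv_iD_i$ for $v\in\R^k$. Each entry of the matrix $(D_iu_j-\delta_{ij})$ is at most $2\eta_{k+1}$ in absolute value. Thus, in operator norm,
\begin{equation}\label{eq:Du}
 \|(D_iu_j)-I\|\le1/5\qquad\text{on }B(o,R).
\end{equation}
Let $\mathcal L$ be the set of $1$-Lipschitz functions on $V$ bounded by $R$, and put $\dist_R=\min\{\dist,R\}$. Lipschitz extension and truncation give a map $\bar u$ that agrees with $u$ on $B(o,2R)$ and has coordinates in $C\mathcal L$.

Fix a scale $r$ and set
\begin{equation}\label{eq:parameters}
 c_0^{-1}\le r\le c_0R,\qquad\ell=\min\{r^{3/2},c_1R\},\qquad t=C_2\ell,\qquad
 T_v=\exp(tL+D_v).
\end{equation}
Here $C_2\ge1$ is so large that $\frac t2L+D_v$ is a Markov generator for $|v|\le8\ell$. We choose $c_1$ small next, and $c_0$ small last. No other constant depends on $c_0$. By decreasing $c_0$ we can make $\sqrt\ell/r$ and $r/\ell$ as small as we wish. The kernel $T_v$ plays the role of a translation by $v$, blurred at scale $\sqrt\ell$.

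The operators $L,D_i$ commute only on $B(o,R)$, but the resulting errors are negligible. These operators are bounded on $\ell^\infty(V)$ and have range one. So reordering a word of length at most $R/2$ in them does not change its row at $z\in B(o,R/2)$.

Now consider a product of at most two letters $D_i$ and at most three exponentials $\exp(aL+D_v)$, with $0\le a\le2t$ and $|v|\le8\ell$. For small $c_1$, the terms of degree greater than $R/2$ in its power series have total norm at most $C2^{-R/4}$. Up to this error, in rows $z\in B(o,R/2)$ we may reorder factors, merge exponentials, and discard entries outside $B(o,R)$. By Duhamel's formula, this also applies to first and second derivatives of $T_v$ in $v$. On functions bounded by $CR^2$ the error is $O(1/R)$. We write $\doteq$ for equality up to such errors.

\begin{lemma}\label{lem:translation}
For $z\in B(o,R/4)$ and $|v|\le4\ell$ there is $z^v\in B(z,R/20)$ with
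\begin{equation}\label{eq:concentration}
 T_v[\dist_R(z^v,\cdot)^2](z)\le C\ell.
\end{equation}
Moreover, for bounded $f$ and $h\in\mathcal L$,
\begin{equation}\label{eq:Tgradient}
 |\nabla T_vf|(z)\le C\ell^{-1/2}\|f\|_\infty,\qquad|\nabla T_vh|(z)\le C.
\end{equation}
\end{lemma}
\begin{proof}
Since $T_vT_{-v}\doteq P_{2t}$, \eqref{eq:displacement} gives $T_vT_{-v}[\dist_R(z,\cdot)](z)\le C\sqrt\ell$. Counting jumps gives $T_v[\dist(z,\cdot)](z)\le2t\le R/100$. By Markov's inequality there is $z^v\in B(z,R/20)$ with $T_{-v}[\dist_R(z,\cdot)](z^v)\le C\sqrt\ell$. Thus $T_{-v}(z^v,\cdot)$ gives mass at least $1/2$ to a ball $B'=B(z,C\sqrt\ell)$.

Let $\widetilde T=\exp(\frac t2L+D_v)$ and $f_0=\dist_R(z^v,\cdot)^2$. Theorem~\ref{thm:DLZ}(v) gives $P_{t/2}\widetilde Tf_0(z)\le CP_t\widetilde Tf_0(y)$ for $y\in B'$. Averaging in $y$, we find
\[
 T_vf_0(z)\doteq P_{t/2}\widetilde Tf_0(z)\le C\,T_{-v}P_t\widetilde Tf_0(z^v)
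 \doteq CP_{5t/2}f_0(z^v)\le C\ell.
\]

Next, \eqref{eq:gradient} and Jensen's inequality give $t\,\Gamma(P_{t/2}\widetilde Tf)\le P_{t/2}\widetilde T(f^2)$. This proves the first bound in \eqref{eq:Tgradient}. For the second, take $f=h-h(z^v)$, so that $f^2\le4f_0$.
\end{proof}

We use these translations to project onto a level set of $u$. Fix $\xi\in\R^k$ and put
\[
 \Sigma_\xi=\{z\in B(o,R/4):|u(z)-\xi|\le\ell\}.
\]
Let $z\in\Sigma_\xi$. Since $\partial_{v_i}T_v\bar u\doteq T_vD_i\bar u$, \eqref{eq:Du} shows that the Jacobian of $v\mapsto T_v\bar u(z)$ is within $1/2$ of the identity on $\{|v|\le4\ell\}$. Also $|T_0\bar u(z)-\xi|\le\ell+C\sqrt\ell\le2\ell$. The contraction principle gives a unique $v(z)$ with $|v(z)|\le4\ell$ and $T_{v(z)}\bar u(z)=\xi$. Define
\[
 \Pi_\xi h(z)=T_{v(z)}h(z),\qquad\pi_\xi z=z^{v(z)}.
\]

\begin{lemma}\label{lem:projection}
Let $h\in\mathcal L$, and omit the index $\xi$.
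\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $|\Pi h(z)-h(\pi z)|\le C\sqrt\ell$ for $z\in\Sigma$.
\item $|\Pi h(z)-\Pi h(z')|\le C$ for adjacent $z,z'\in\Sigma$.
\item $|D_i\Pi h(z)|\le C\ell^{-1/2}$ if $B(z,1)\subseteq\Sigma$.
\item For $x,y\in\Sigma\cap B(o,R/20)$,
\[
 \dist(x,y)\le C\bigl(|u(x)-u(y)|+\dist(\pi x,\pi y)+\sqrt\ell\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{eq:concentration}.

Let $z\sim z'$ lie in $\Sigma$ and put $v=v(z)$. The Jacobian bound and \eqref{eq:Tgradient} give
\[
 |v(z')-v|\le2|T_v\bar u(z')-\xi|=2|\nabla_{zz'}T_v\bar u|\le C.
\]
The function $D_jh$ is bounded. By \eqref{eq:Tgradient}, the values of $\partial_{v_j}T_vh\doteq T_vD_jh$ at $z$ and $z'$ differ by $O(\ell^{-1/2})$. For the same reason, $\partial_{v_i}\partial_{v_j}T_vh\doteq D_iT_vD_jh=O(\ell^{-1/2})$, uniformly for parameters of length at most $4\ell$. Taylor's formula gives
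\[
 \nabla_{zz'}\Pi h=\nabla_{zz'}T_vh+\sum_j\bigl(v_j(z')-v_j(z)\bigr)T_vD_jh(z)+O(\ell^{-1/2}).
\]
This proves (ii). Summing against the coefficients of $D_i$, we get
\[
 D_i\Pi h(z)=\sum_j\bigl(\delta_{ij}+D_iv_j(z)\bigr)T_vD_jh(z)+O(\ell^{-1/2}).
\]
Apply this identity to the coordinates of $\bar u$. The left side vanishes because $\Pi\bar u\equiv\xi$. The matrix $(T_vD_j\bar u_l(z))$ has a bounded inverse by \eqref{eq:Du}. Hence $\delta_{ij}+D_iv_j(z)=O(\ell^{-1/2})$, and (iii) follows.

For (iv), put $v=v(x)$, $v'=v(y)$, $w=v-v'$, and $E=\dist(\pi x,\pi y)+\sqrt\ell$. The function $f=T_{-v'}h$ is bounded by $R$ and satisfies $|\nabla f|\le C$ on $B(o,R/4)$. Since $\pi x\in B(o,R/10)$, we have $|f-f(\pi x)|\le C\dist_R(\pi x,\cdot)$ on $V$. The same holds at $\pi y$. Thus \eqref{eq:concentration} gives $|T_vf(x)-T_{v'}f(y)|\le CE$. Now
\[
 T_{v'}f(y)\doteq P_{2t}h(y),\qquad
 T_vf(x)\doteq P_{2t}h(x)+\int_0^1e^{2tL+\theta D_w}D_wh(x)\dd\theta.
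\]
Using \eqref{eq:displacement}, we obtain for every $h\in\mathcal L$
\[
 \Bigl|h(y)-h(x)-\int_0^1e^{2tL+\theta D_w}D_wh(x)\dd\theta\Bigr|\le CE.
\]
The choice $h=\dist_R(x,\cdot)$ gives $\dist(x,y)\le C(|w|+E)$. The coordinates of $\bar u$ and \eqref{eq:Du} give $|w|\le2|u(x)-u(y)|+CE$. This proves (iv).
\end{proof}

\subsection{Single-scale maps with decaying gradient}

\begin{proposition}\label{prop:transversal}
Let $0\le k\le d$, and let $u$ be a $(k,\eta_k)$-splitting map on $B(o,KR)$. Put $\varrho=\min\{r_{k+1},R\}$. For $c_0^{-1}\le r\le c_0R$ there is $g_r:V\to\R^{N}$, with $N\le C$ and $|g_r|\le Cr$, such that
\begin{equation}\label{eq:decay}
 |\nabla g_r|(z)\le C\Bigl(\frac{\varrho(z)}r\Bigr)^\alpha+C\frac rR\qquad(z\in B(o,R/10)).
\end{equation}
Moreover, for $x,y\in B(o,R/20)$ with $r\le\dist(x,y)\le2r$,
\begin{equation}\label{eq:separation}
 |g_r(x)-g_r(y)|+|u(x)-u(y)|\ge cr.
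\end{equation}
\end{proposition}
\begin{proof}
Put $\zeta=r^{-1/2}+r/R$. We first construct a map $g$ satisfying \eqref{eq:separation} and
\begin{equation}\label{eq:g}
 |g|\le Cr,\qquad|\nabla g|\le C,\qquad|D_ig|\le C\zeta\qquad\text{on }V.
\end{equation}
Let $H$ be given by Lemma~\ref{lem:single} at scale $r$, with a constant $A\ge2$ chosen below. If $k=0$, take $g=H$.

For $k\ge1$, use the notation of Section~\ref{sec:translations}, and let $\xi$ range over the lattice $\frac\ell{4\sqrt k}\Z^k$. Split this lattice into boundedly many $2\ell$-separated classes $X$. Choose $(C/\ell)$-Lipschitz functions $0\le\phi_\xi\le1$ with
\[
 \begin{aligned}
 \phi_\xi&=1\quad\text{on }B(o,R/20)\cap\{|u-\xi|\le\ell/4\},\\
 \phi_\xi&=0\quad\text{off }B(o,R/10)\cap\{|u-\xi|\le\ell/2\}.
 \end{aligned}
\]
Set $g=\bigl(\sum_{\xi\in X}\phi_\xi\,\Pi_\xi H\bigr)_X$. Since $\ell^{-1/2}+r/\ell\le C\zeta$, Lemma~\ref{lem:projection}(ii) and (iii) give \eqref{eq:g}.

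Given $x,y$ as in \eqref{eq:separation}, choose $\xi$ with $|u(x)-\xi|\le\ell/8$. Since $r/\ell$ is small, $\phi_\xi(x)=\phi_\xi(y)=1$, and a geodesic from $x$ to $y$ stays in $\Sigma_\xi$. Lemma~\ref{lem:projection}(i) and (ii), with $h=\dist_R(\pi_\xi x,\cdot)$, give $\dist(\pi_\xi x,\pi_\xi y)\le Cr$. By (iv), either $|u(x)-u(y)|\ge cr$ or $\dist(\pi_\xi x,\pi_\xi y)\ge cr$. Choose $A$ so that the latter distance then lies in $[r/A,Ar]$. In that case (i) gives
\[
 |g(x)-g(y)|\ge|H(\pi_\xi x)-H(\pi_\xi y)|-C\sqrt\ell\ge r/(8A).
\]

Now let $s=c_2r$, with $c_2$ small, and set
\[
 g_r=(I-s^2L)^{-1}g=\int_0^\infty e^{-\theta}P_{s^2\theta}g\dd\theta.
\]
We take $c_0\le c_2$, so that $s\ge1$. By \eqref{eq:gradient} and \eqref{eq:displacement}, $|\nabla g_r|\le C$ and $|g_r-g|\le Cs$. So \eqref{eq:separation} holds for $g_r$ if $c_2$ is small. Since $s^2Lg_r=g_r-g$, we also have $s|Lg_r|+s^2|\nabla Lg_r|\le C$.

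Each coordinate $w$ of $D_ig_r$ is bounded by $C$. Because $D_i$ commutes with $L$ on $B(o,R)$, it satisfies $|(I-s^2L)w|\le C\zeta$ there. The maximum principle on the finite set $B(o,R/2)$ gives
\[
 |w|\le C\zeta+C(1-\chi_{o,R/4})+C's^2R^{-2}.
\]
Thus $|D_ig_r|\le C\zeta$ on $B(o,R/4)$. By Corollary~\ref{cor:killing}, a fixed multiple of each coordinate of $g_r$ satisfies the hypotheses of Lemma~\ref{lem:decay} on $B(z,s)$, for every $z\in B(o,R/10)$.

If $r_{k+1}(z)\le R$, this proves \eqref{eq:decay}, because $r^{-1/2}\le(\varrho(z)/r)^\alpha$. Otherwise \eqref{eq:decay} follows from $|\nabla g_r|\le C$.
\end{proof}

\section{Euclidean embedding}\label{sec:embedding}

\subsection{Proof of the embedding theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the following statement by downward induction on $k$.
\begin{quote}
$(E_k)$ There are $N_k,C_k$, depending only on $Q,\kappa$, such that if $R\ge40$ and $B(o,KR)$ carries a $(k,\eta_k)$-splitting map, then $(B(o,R/40),\dist)$ embeds in $\R^{N_k}$ with distortion at most $C_k$.
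\end{quote}
The statement $(E_{d+1})$ is vacuous. Assume $(E_{k+1})$, and let $u$ be as in $(E_k)$. The function $\varrho=\min\{r_{k+1},R\}$ is $1$-Lipschitz. Put $\lambda=\varrho/(4000K)$. We treat three kinds of pairs $x,y\in B(o,R/40)$. Geodesics between such points stay in $B(o,R/20)$.

\emph{Pairs with $\dist(x,y)\le\lambda(x)$.}
Take a maximal family of vertices $x_j$ with $\dist(x_i,x_j)>\max\{\lambda_i,\lambda_j\}$ for $i\ne j$, where $\lambda_j=\lambda(x_j)$. Since $\lambda$ is $\frac1{100}$-Lipschitz, the balls $B(x_j,2\lambda_j)$ cover $V$, and intersecting balls $B_j=B(x_j,10\lambda_j)$ have comparable radii. By doubling, the $B_j$ split into boundedly many families of disjoint balls.

If $10\lambda_j\ge1$, then $B(x_j,\varrho(x_j)/10)$ carries a $(k+1,\eta_{k+1})$-splitting map. So $(E_{k+1})$ gives a $C_{k+1}$-Lipschitz map $F_j:B_j\to\R^{N_{k+1}}$ that does not decrease distances and has $F_j(x_j)=0$. If $10\lambda_j<1$, then $B_j$ is a point and we put $F_j=0$.

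Multiply $F_j$ by $\min\{1,(2-\dist(x_j,\cdot)/(5\lambda_j))_+\}$. Sum within each family, and take the direct sum over the families. The result is a $C$-Lipschitz map $W$ on $V$. A pair with $\dist(x,y)\le\lambda(x)$ lies in some $B(x_j,4\lambda_j)$, so $|W(x)-W(y)|\ge\dist(x,y)$.

\emph{Pairs with $\dist(x,y)>\lambda(x)$ and $A\le\dist(x,y)\le R/A$.}
Here $A\ge2/c_0$ is a constant chosen below. Let $r$ range over the powers of two in $[A/2,R/A]$, and set
\[
 f_r=\min\{1,(5-\lambda/r)_+\}\,g_r,
\]
with $g_r$ from Proposition~\ref{prop:transversal}. For adjacent $z,z'\in B(o,R/20)$, \eqref{eq:decay} gives
\begin{equation}\label{eq:summable}
 |\nabla_{zz'}f_r|\le C\Bigl(\Bigl(\frac{\lambda(z)}r\Bigr)^\alpha+\frac rR\Bigr)\1_{\{\lambda(z)\le6r\}}.
\end{equation}
Indeed, the cutoff contributes at most $C$, and only when $\lambda(z)\ge3r$. The sum of \eqref{eq:summable} over $r$ is bounded. Hence, for every integer $M\ge1$, the maps
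\[
 \Phi_i=\sum_{\log_2r\equiv i\ (\mathrm{mod}\ M)}f_r\qquad(0\le i<M)
\]
are $C$-Lipschitz on $B(o,R/40)$.

Given $x,y$, choose $r$ with $r\le\dist(x,y)<2r$, and let $i\equiv\log_2r\pmod M$. Along a geodesic from $x$ to $y$ we have $\lambda\le4r$, so $f_r=g_r$ there. The smaller scales in $\Phi_i$ contribute at most $C2^{-M}r$ to $|\Phi_i(x)-\Phi_i(y)|$, because $|f_{r'}|\le Cr'$. By \eqref{eq:summable}, the larger scales contribute at most $Cr(2^{-\alpha M}+A^{-1})$. Thus \eqref{eq:separation} gives
\[
 |\Phi_i(x)-\Phi_i(y)|+|u(x)-u(y)|\ge cr-Cr\bigl(2^{-\alpha M}+A^{-1}\bigr)\ge cr/2,
\]
once $M$ and $A$ are fixed sufficiently large.

\emph{Pairs with $\dist(x,y)\le A$ or $\dist(x,y)\ge R/A$.}
These are separated proportionally to their distance by the maps $H_1$ and $H_R$ of Lemma~\ref{lem:single} at scales $1$ and $R$.

The map $(u,W,\Phi_0,\dots,\Phi_{M-1},H_1,H_R)$ therefore proves $(E_k)$. The hypothesis of $(E_0)$ is empty, so all balls embed in $\R^{N_0}$ with distortion at most $C_0$. Normalize the embeddings of $B(o,n)$ to vanish at $o$ and to have lower Lipschitz constant one. A pointwise convergent subsequence gives $F$.
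\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
A finitely generated virtually abelian group is quasi-isometric to some $\Z^n$, which satisfies $\CD(0,\infty)$. Conversely, by Theorem~\ref{thm:main} the group embeds quasi-isometrically in $\R^N$. It therefore has polynomial growth and is virtually nilpotent \cite{Gromov}. So it is quasi-isometric to a simply connected nilpotent Lie group containing one of its finite-index subgroups as a lattice. Pauls \cite{Pauls} proved that such a Lie group embeds quasi-isometrically in a Euclidean space only if it is abelian.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:harmonic}]
Apply \eqref{eq:gradient} to truncations of $u$ and pass to the limit. Since $P_tu=u$, \eqref{eq:displacement} gives
\[
 2t\,\Gamma u(x)\le P_tu^2(x)\le C_u\bigl(1+\dist(o,x)^2+t\bigr).
\]
Letting $t\to\infty$ shows that $\Gamma u$ is bounded. If $u$ is not constant, normalize so that $\sup\Gamma u=1$. Given $\eta>0$, choose a centre at which $\Gamma u\ge1-\delta$. Theorem~\ref{thm:rigidity} then applies for every $R$, so $\Gamma u\ge1-\eta$ on $V$. Thus $\Gamma u\equiv1$. The dimension bound follows from Theorem~\ref{thm:flat}.
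\end{proof}

\begin{remark}
The constants in Theorem~\ref{thm:main} come from compactness arguments and are not explicit. Also, \eqref{eq:geometry} is more restrictive than the lower bound $p(x,y)\ge\eps$ assumed in \cite{DLZ}. Finiteness of $Q$ is essential to our proof of Lemma~\ref{lem:model}.
\end{remark}

\begin{question}
Does Theorem~\ref{thm:main} remain true if $Q$ is replaced by an interval $[\eps,1]$? For simple graphs, can $N$ and $C$ be taken polynomial in $d$?
\end{question}

\begin{question}
Does the same embedding theorem hold for bounded-degree graphs of nonnegative Ollivier curvature?
\end{question}

\end{document}
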